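\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\vp}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\hdim}{dim_H}
\DeclareMathOperator{\supp}{supp}

\title[Dot product sets]{The Falconer threshold for dot products is $(d+1)/2$ exactly in odd dimensions}
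\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Borel set $A\subset\R^d$ with $\hdim(A)>(d+1)/2$ is known to determine a set of dot products of positive Lebesgue measure. We prove that this threshold is sharp if and only if $d$ is odd. For even $d$ the true threshold is still at least $d/2+1/4$, so the dot product analog of Falconer's distance conjecture fails in every dimension. For pinned dot products we show that $(d+1)/2$ is sharp for all $d$. The improvement in even dimensions follows a scheme of Shmerkin: we extract the branching structure of near-extremizers of the classical bound, and defeat it with a second estimate, which here comes from the sum-product theory of Bourgain and Li.
\end{abstract}

\maketitle

\section{Introduction}

For $A\subset\R^d$, $d\ge2$, and $y\in\R^d$, the \emph{dot product set} and the \emph{pinned dot product set} are
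\[
\Pi(A)=\{x\cdot x':x,x'\in A\},\qquad \Pi_y(A)=\{x\cdot y:x\in A\}.
\]
The Falconer problem for dot products asks for the smallest number $s_d$ such that $\Pi(A)$ has positive Lebesgue measure for every Borel set with $\hdim(A)>s_d$. For distances, Falconer \cite{F85} proved that $(d+1)/2$ suffices and that nothing below $d/2$ does. After a long series of improvements, a proof that $d/2$ is the correct value for distances was recently announced \cite{OAI}; see also \cite{ILLLR}.

For dot products, as far as we know, the best available bounds have remained
\begin{equation}\label{eq:known}
d/2\le s_d\le (d+1)/2
\end{equation}
in every dimension. The lower bound comes from Falconer's lattice example. The upper bound was proved by Erdo\u{g}an, Hart and Iosevich \cite{EHI} and by Eswarathasan, Iosevich and Taylor \cite{EIT}. It even holds for $\Pi_y(A)$ with a suitable $y\in A$: the directions of the points of $A$ form a set of dimension at least $\hdim(A)-1$, while by \cite{F82} the directions onto which $A$ has null projection form a set of dimension at most $d-\hdim(A)$. The method of \cite{F85,EIT} also gives
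\begin{equation}\label{eq:dim}
\hdim(\Pi(A))\ge\min\{1,\hdim(A)-(d-1)/2\}.
\end{equation}
Iosevich and Senger \cite{IS} showed that the estimate for a single dot product, on which that method rests, fails below $(d+1)/2$. This does not decide whether the threshold itself can be lowered. We refer to \cite{BMS} for further background.

We show that the answer depends on the parity of $d$.

\begin{theorem}\label{thm:even}
For each even $d\ge2$ there is $\e_d>0$ such that $|\Pi(A)|>0$ for all Borel sets $A\subset\R^d$ with $\hdim(A)>(d+1)/2-\e_d$.
\end{theorem}

\begin{theorem}\label{thm:odd}
Let $d\ge3$ be odd and $\gamma\in(0,1]$. There is a compact set $A\subset\R^d$ with
\[
\hdim(A)=(d-1)/2+\gamma\qquad\text{and}\qquad\cH^\gamma(\Pi(A))=0.
\]
In particular, $s_d=(d+1)/2$ and \eqref{eq:dim} is sharp.
\end{theorem}

Thus $s_d=(d+1)/2$ if and only if $d$ is odd. The next result shows that the value $d/2$ suggested by distances is wrong in even dimensions as well, and that Theorem \ref{thm:even} has no pinned version.

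\begin{theorem}\label{thm:examples}
Let $d\ge2$ be even.
\begin{enumerate}[\rm(i)]
\item There is a compact $A\subset\R^d$ with $\hdim(A)\ge d/2+1/4$ and $|\Pi(A)|=0$.
\item There is a compact $A\subset\R^d$ with $\hdim(A)=(d+1)/2$ such that $|\Pi_y(A)|=0$ for all $y\in A$.
\end{enumerate}
\end{theorem}

So the pinned threshold is $(d+1)/2$ in all dimensions, and in even dimensions it differs from the unpinned one. In the plane we get $5/4\le s_2<3/2$. We do not determine $s_d$ for even $d$, and we have not computed a value for $\e_d$.

The plan of the proof of Theorem \ref{thm:even} is taken from Shmerkin's work on distance sets \cite{Sh}, which builds on his work with Keleti \cite{KS}. One encodes the branching of a measure in a Lipschitz function, shows that this function is heavily constrained whenever a known bound is nearly attained, and then applies an unrelated estimate on a range of scales read off from the function. In our setting the relevant measure is the distribution of directions, in $d-1$ variables, and the known bound is an uncertainty principle. Near equality forces a range of scales on which the directions look $(d-1)/2$-dimensional. On that range we use Li's version \cite{Li} of Bourgain's Fourier decay theorem \cite{B10} to produce two almost orthogonal sets of dimension $(d-1)/2$ in $\R^{d-1}$. This is impossible unless $(d-1)/2$ is an integer. The use of sum-product estimates to improve an uncertainty principle goes back to Bourgain and Dyatlov \cite{BD}, who treated limit sets of Fuchsian groups.

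When $(d-1)/2$ is an integer the extremal structure exists: there are two subspaces of dimension $(d+1)/2$ between which the dot product has rank one. The point of Theorem \ref{thm:odd} is that a single set can place all of its pairs of points near such pairs of subspaces, if different pairs are handled at different scales. Assigning tasks to scales in this way is familiar from the constructions of Keleti \cite{Ke} and M\'ath\'e \cite{Ma}. We organize it as a Baire category argument for measures, in the manner of K\"orner \cite{Ko}.

Section \ref{sec:notation} fixes notation. Sections \ref{sec:UP} and \ref{sec:comb} introduce the branching functions and analyze the near-extremal ones. Section \ref{sec:SP} contains the second estimate, and Section \ref{sec:baire} the category argument. The three theorems are proved in Section \ref{sec:proofs}.

\section{Notation}\label{sec:notation}

We write $X\lesssim Y$ if $X\le CY$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. The constant may depend on all fixed parameters, but never on the scales $R,\de,r$ or on the index of a sequence. The constants in exponents of the form $O(\e)$ and $O(\eta)$ do not depend on $\e$ or $\eta$.

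We put $n=d-1$, $e(t)=e^{2\pi it}$ and $\wh\mu(\xi)=\int e(-\xi\cdot x)\,d\mu(x)$. Hausdorff content is denoted $\cH^\gamma_\infty$, and $U\cdot U'=\{x\cdot y:x\in U,y\in U'\}$. For a finite measure $\mu$ on $\R^k$ let
\[
\mu^*(r)=\sup_x\mu(B(x,r)).
\]
The following standard bounds come from majorizing the indicator of a ball by a function with compactly supported Fourier transform. If $|h|\le1$ and $z\in\R^k$, then
\begin{align}
\int_{B(z,1/r)}|\wh{h\mu}|^2&\lesssim r^{-k}\mu^*(r)\mu(\R^k),\label{eq:L2}\\
\mu^*(r)&\lesssim r^k\int_{B(0,1/r)}|\wh\mu|.\label{eq:L1}
\end{align}

Fix a smooth, compactly supported probability density $\chi$ on $\R^n$ with $\wh\chi\ge0$. When a scale $\de$ is understood, the smoothed autocorrelation of a measure $\beta$ on $\R^n$ is
\[
D_\beta(v)=\iint\de^{-n}\chi\big((v-q+q')/\de\big)\,d\beta(q)\,d\beta(q').
\]
Then $0\le D_\beta\lesssim\de^{-n}\beta^*(\de)\beta(\R^n)$ and $\wh{D_\beta}(\zeta)=|\wh\beta(\zeta)|^2\wh\chi(\de\zeta)\ge0$.

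\section{Branching functions and the uncertainty principle}\label{sec:UP}

\subsection{Logarithmic coordinates}

Let $\Omega=[0,c_0]^n$, with $c_0$ so small that $|\theta||\vp|\le1/100$ for $\theta\in[-1,2]^n$ and $\vp\in\Omega$. If $x=e^u(1,\theta)$ and $y=e^{u'}(1,\vp)$, then
\[
\log(x\cdot y)=u+u'+\psi(\theta,\vp),\qquad\psi(\theta,\vp)=\log(1+\theta\cdot\vp).
\]
With $w=1+\theta\cdot\vp$, the mixed Hessian of $\psi$ and its inverse are
\begin{equation}\label{eq:C}
C(\theta,\vp)=w^{-1}(\Id-w^{-1}\vp\theta^T),\qquad C(\theta,\vp)^{-1}=w(\Id+\vp\theta^T).
\end{equation}
Both are within $1/10$ of the identity in the above range.

Suppose that $A$ is Borel and $\hdim(A)>s>0$. By Frostman's lemma and after a rotation, a compact subset of $A$ carries a probability measure $\mu$ which, in the coordinates $(u,\theta)$, is supported in $\R\times\Omega$ and satisfies $\mu^*(r)\lesssim r^s$. Let $\sigma$ be the distribution of $\theta$ under $\mu$, so that
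\begin{equation}\label{eq:sigma}
\sigma^*(r)\lesssim r^{s-1}\qquad(0<r\le1).
\end{equation}
Let $\nu$ be the distribution of $\log(x\cdot y)$ under $\mu\times\mu$. Our aim is to estimate $\wh\nu$. The first tool is the usual uncertainty principle for oscillatory kernels.

\begin{lemma}\label{lem:UP}
Let $\alpha,\beta$ be finite measures on $[0,1]^k$. Let $\Psi(p,q)$ be real and smooth in $p\in[-1,2]^k$, with bounded $p$-derivatives. Assume that for $q,q'\in\supp\beta$ the function $\Psi(\cdot,q)-\Psi(\cdot,q')$ has gradient of size $\gtrsim|q-q'|$ and all derivatives of size $\lesssim|q-q'|$. Then for $\de\in(0,1]$,
\[
\int\Big|\int h(q)e(\Psi(p,q)/\de)\,d\beta(q)\Big|^2d\alpha(p)\lesssim\de^{-k}\alpha^*(\de)\beta^*(\de)\int|h|^2\,d\beta.
\]
\end{lemma}
\begin{proof}
Call the inner integral $H(p)$. The Sobolev inequality on cubes of side $\approx\de$ gives
\[
\int|H|^2d\alpha\lesssim\de^{-k}\alpha^*(\de)\sum_{|j|\le k}\int_{[0,1]^k}|\de^{|j|}\partial^jH|^2.
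\]
Each $\de^{|j|}\partial^jH$ has the same form as $H$, with an amplitude whose $p$-derivatives are bounded. Insert a smooth cutoff, expand the square and integrate by parts. Each term of the sum is then
\[
\lesssim\iint|h(q)h(q')|(1+|q-q'|/\de)^{-k-1}\,d\beta(q)\,d\beta(q')\lesssim\beta^*(\de)\int|h|^2d\beta,
\]
by Schur's test.
\end{proof}

Fix an integer $m\ge1$, put $\e=1/m$, and let $R$ run over the large powers of $2^m$. We consider frequencies $\xi\in[R,2^mR]$. A \emph{level} is a number $a\in\e\Z\cap[0,1]$, and a cube of level $a$ is a half-open dyadic cube of side $R^{-a}$ with positive $\sigma$-measure. We identify a cube $Q_\theta$ of level $1$ with its lower corner $\theta\in\Omega$. If $X,Y$ are sets of such corners, $\nu_{X,Y}$ denotes the part of $\nu$ that comes from pairs of points whose directions lie in $\bigcup_{\theta\in X}Q_\theta$ and $\bigcup_{\vp\in Y}Q_\vp$ respectively. Note that $\nu_{X,Y}=\nu_{Y,X}$.

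\begin{lemma}\label{lem:discrete}
There are $c_j\ge0$ with $\sum_jc_j\lesssim1$ and functions $h_{j,\theta},h'_{j,\vp}$ such that
\[
|\wh{\nu_{X,Y}}(\xi)|\le\sum_jc_j\Big|\sum_{\theta\in X,\,\vp\in Y}h_{j,\theta}(\xi)h'_{j,\vp}(\xi)e(\xi\psi(\theta,\vp))\Big|\qquad(R\le\xi\le2^mR).
\]
Here $|h_{j,\theta}|\le\sigma(Q_\theta)$ and $\sum_\theta\int_R^{2^mR}|h_{j,\theta}|^2\lesssim R^{1-s}$, and the same holds for $h'$.
\end{lemma}
\begin{proof}
The factor $e(\xi[\psi(\theta+p/R,\vp+q/R)-\psi(\theta,\vp)])$ is a smooth function of the bounded variables $(\xi/R,\theta,p,\vp,q)$, with derivatives bounded independently of $R$. Multiply it by a cutoff and expand it in a Fourier series. This separates the variables in the integral defining $\wh{\nu_{X,Y}}(-\xi)$ and gives the inequality, with
\[
h_{j,\theta}(\xi)=\int_{\R\times Q_\theta}\omega_j(\theta')e(\xi u)\,d\mu(u,\theta')
\]
for unimodular functions $\omega_j$ independent of $\xi$. The $L^2$ bound follows from \eqref{eq:L2}, applied to the distribution of $u$ under $\mu|_{\R\times Q_\theta}$ and summed over $\theta$.
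\end{proof}

We pause to recover the classical bounds. Lemma \ref{lem:UP}, with $\de=1/R$ and counting measures, shows that the matrix $(e(\xi\psi(\theta,\vp)))$ has norm $\lesssim R^{n/2}$. Hence Lemma \ref{lem:discrete} yields $\int_R^{2^mR}|\wh\nu|\lesssim R^{(d+1)/2-s}$. If $s>(d+1)/2$ then $\nu$ has a bounded density. If $s<(d+1)/2$ then $\nu^*(r)\lesssim r^{s-(d-1)/2}$ by \eqref{eq:L1}. This proves the upper bound in \eqref{eq:known}, and also \eqref{eq:dim}.

\subsection{Two estimates on a range of scales}

Discard the cubes of level $1$ with $\sigma$-measure below $R^{-n-1}$. Their total measure is at most $1/R$. Put two of the remaining cubes in the same \emph{class} if, at each level, the measures of their ancestors lie in the same interval $(2^{-i-1},2^{-i}]$. There are $\lesssim(\log R)^m$ classes.

\begin{definition}
The \emph{branching function} $f:[0,1]\to\R$ of a class $X$ is defined at each level $a$ by letting $R^{-f(a)}$ be the power of $2$ such that
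\[
\tfrac12R^{-f(a)}<\sigma(I)\le R^{-f(a)}
\]
for the cubes $I$ of level $a$ that meet $X$. It is linear between consecutive levels.
\end{definition}

Then $f(0)=0$ and $f$ is nondecreasing. For levels $a\le a'$, a cube of level $a$ contains at most $2R^{f(a')-f(a)}$ cubes of level $a'$ that meet $X$.

Let $X,Y$ be classes with branching functions $f,g$. Put
\[
F(t)=f(t)-nt/2,\qquad G(t)=g(t)-nt/2,
\]
\[
\cK=\sup_{R\le\xi\le2^mR}\ \sup_{|h|\le1}\ R^{-f(1)}\sum_{\theta\in X}\Big|R^{-g(1)}\sum_{\vp\in Y}h(\vp)e(\xi\psi(\theta,\vp))\Big|^2.
\]
By Lemma \ref{lem:discrete} and Cauchy--Schwarz in $\theta$,
\begin{equation}\label{eq:nuK}
\int_R^{2^mR}|\wh{\nu_{X,Y}}|^2\lesssim R^{1-s+f(1)}\cK.
\end{equation}

Now let $a,b$ be levels with $a+b\le1$, and write
\[
\ell=1-a-b,\qquad\de=R^{-\ell}.
\]
We use $I$ and $J$ for cubes of levels $a$ and $b$, and $\theta_I,\vp_J$ for their lower corners. Let $\alpha_I$ be $R^{f(a)-f(1)}$ times counting measure on $R^a((X\cap I)-\theta_I)$. Let $\beta_J$ be $R^{g(b)-g(1)}$ times counting measure on $R^b((Y\cap J)-\vp_J)$. These are measures on $[0,1]^n$ of mass at most $2$, and for each level $t\le\ell$,
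\begin{equation}\label{eq:local}
\alpha_I^*(R^{-t})\lesssim R^{-nt/2+F(a)-F(a+t)},\qquad\beta_J^*(R^{-t})\lesssim R^{-nt/2+G(b)-G(b+t)}.
\end{equation}

\begin{prop}\label{prop:two}
With the above notation,
\begin{equation}\label{eq:first}
\cK\lesssim R^{F(a)-F(1-b)+G(b)-G(1-a)}.
\end{equation}
If moreover $\ell\le\min(a,b)$, then
\begin{equation}\label{eq:second}
\cK^2\lesssim\max_I\alpha_I^*(\de)\sum_{I,J,J'}\sigma(I)\sigma(J)\sigma(J')\,\big\langle D_{\beta_J}\circ(C_{IJ}^{-1}C_{IJ'}),D_{\beta_{J'}}\big\rangle,
\end{equation}
where $C_{IJ}=C(\theta_I,\vp_J)$ and the inner product is that of $L^2(\R^n)$.
\end{prop}
\begin{proof}
Fix $\xi$ and $h$. If $\theta=\theta_I+R^{-a}p$ and $\vp=\vp_J+R^{-b}q$, then $\xi\psi(\theta,\vp)$ is the sum of a function of $p$, a function of $q$, and $\Psi_{IJ}(p,q)/\de$, where
\begin{equation}\label{eq:Psi}
\Psi_{IJ}(p,q)=\frac\xi R\int_0^1\!\!\int_0^1p\cdot C(\theta_I+tR^{-a}p,\vp_J+t'R^{-b}q)q\,dt\,dt'.
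\end{equation}
By Cauchy--Schwarz in $J$, the expression defining $\cK$ is $\lesssim\sum_{I,J}\sigma(I)\sigma(J)\cK_{IJ}$, where
\[
\cK_{IJ}=\int\Big|\int h_{IJ}(q)e(\Psi_{IJ}(p,q)/\de)\,d\beta_J(q)\Big|^2d\alpha_I(p),\qquad|h_{IJ}|\le1.
\]
The mixed Hessian of $\Psi_{IJ}$ is $(\xi/R)C(\theta,\vp)$ and $C$ is close to the identity. So Lemma \ref{lem:UP} applies, and together with \eqref{eq:local} it gives \eqref{eq:first}.

Suppose $\ell\le\min(a,b)$, and let $T=\xi/(R\de)\approx\de^{-1}$. By \eqref{eq:Psi}, the function $\Psi_{IJ}/\de-Tp\cdot C_{IJ}q$ has bounded derivatives of all orders. Expand the square in $\cK_{IJ}$ and treat this function as part of a smooth amplitude. We get
\[
\cK_{IJ}\lesssim\iint W_I(TC_{IJ}(q-q'))\,d\beta_J(q)\,d\beta_J(q'),\qquad W_I=|\wh{\alpha_I}|*(1+|\cdot|)^{-n-1}.
\]
The values of $W_I$ at points a bounded distance apart are comparable. Therefore
\[
\cK_{IJ}\lesssim\int_{|z|\lesssim1}W_I(Tz)D_{\beta_J}(C_{IJ}^{-1}z)\,dz.
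\]
By \eqref{eq:L2} and Minkowski's inequality, $\int_{|z|\lesssim1}W_I(Tz)^2dz\lesssim\alpha_I^*(\de)$. Cauchy--Schwarz in $(I,z)$ now gives
\[
\Big(\sum_{I,J}\sigma(I)\sigma(J)\cK_{IJ}\Big)^2\lesssim\max_I\alpha_I^*(\de)\sum_I\sigma(I)\int\Big(\sum_J\sigma(J)D_{\beta_J}(C_{IJ}^{-1}z)\Big)^2dz.
\]
Expanding the square and substituting $z=C_{IJ'}v$, we obtain \eqref{eq:second}.
\end{proof}

\section{Combinatorics of near-extremal branching functions}\label{sec:comb}

In this section $s=(d+1)/2-\e$, so the right-hand side of \eqref{eq:nuK} equals $R^{F(1)+\e}\cK$. We call the pair of classes $(X,Y)$ \emph{near-extremal} if
\[
F(1)\le G(1)\qquad\text{and}\qquad\cK\ge R^{-F(1)-2\e}.
\]
The first estimate of Proposition \ref{prop:two} forces the two functions of such a pair to be almost mirror images.

\begin{lemma}\label{lem:stability}
If $R$ is large and $(X,Y)$ is near-extremal, then $\cK\ge R^{-5\e}$, $G\ge-2\e$, $G(1)\le3\e$, the function $G$ is $(n+6)$-Lipschitz, and
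\[
|F(1-t)-G(t)|\le3\e\qquad(0\le t\le1).
\]
\end{lemma}
\begin{proof}
The bound $G\ge-2\e$ follows from \eqref{eq:sigma}. By \eqref{eq:first}, for all levels with $a+b\le1$,
\[
F(1-b)-F(a)+G(1-a)-G(b)\le F(1)+3\e.
\]
Taking $a=b=0$ gives $F(1)\le G(1)\le3\e$, whence $\cK\ge R^{-5\e}$. Taking $a=0$ gives $F(1-b)-G(b)\le3\e$, and taking $b=0$ gives $G(1-a)-F(a)\le3\e$. Finally, the slopes of $F$ and $G$ are at least $-n/2$, and for each level $t<1$,
\[
G(t+\e)-G(t)\le F(1-t-\e)-F(1-t)+6\e\le(n/2+6)\e.\qedhere
\]
\end{proof}

The next lemma finds the range of scales on which we will use the second estimate.

\begin{lemma}\label{lem:window}
Let $\eta\in(0,1)$, and let $G:[0,1]\to\R$ be $K$-Lipschitz with $G\ge-\eta/16$ and $G(0),G(1)\le\eta/16$. Put $L=\eta/(16(K+1))$. Then there is $[t_0,t_1]\subset[2L,1-2L]$ with $L\le t_1-t_0\le2L$ such that
\[
G(t_1)\le G(t_0)+\eta(t_1-t_0),\qquad G(t)\ge G(t_0)-\eta(t_1-t_0)\quad\text{on }[t_0,t_1].
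\]
\end{lemma}
\begin{proof}
Let $\wt G(t)=G(t)+\eta\min(t,1-t)$, and let $H$ be the largest number such that $\wt G\ge H$ on some closed interval of length $L$. The interval centered at $1/2$ shows that $H\ge3\eta/16$. Since $\wt G(t)\le(K+1)\min(t,1-t)+\eta/16$, the set $\{\wt G\ge H\}$ lies in $[2L,1-2L]$.

Take a component of this set of length at least $L$, with left endpoint $t_0$. Then $\wt G=H$ at both of its endpoints. Let $t_1$ be the first point of $[t_0+L,1]$ at which $\wt G=H$. We have $t_1\le t_0+2L$, since otherwise $\wt G>H$ on $[t_0+L,t_0+2L]$. So $\wt G\ge\wt G(t_0)=\wt G(t_1)$ on $[t_0,t_1]$. The claim follows because $\wt G-G$ is $\eta$-Lipschitz.
\end{proof}

\begin{corollary}\label{cor:window}
Let $\eta\in(0,1)$. If $\e$ is small enough in terms of $\eta$ and $d$, $R$ is large, and $(X,Y)$ is near-extremal, then there are levels $a,b$ with $\eta/(32(n+7))\le\ell\le\min(a,b)$ such that for all $I,J$,
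\[
\cK\ge\de^\eta,\qquad\alpha_I^*(\de)\le\de^{n/2-2\eta},\qquad\beta_J^*(r)\le\de^{-2\eta}r^{n/2}\quad(\de\le r\le1).
\]
\end{corollary}
\begin{proof}
By Lemma \ref{lem:stability} we can apply Lemma \ref{lem:window} with $K=n+6$. Let $b$ and $1-a$ be the first and last levels in $[t_0,t_1]$. Then $L/2\le\ell\le2L\le\min(a,b)$. Moreover $G(b)-G(b+t)\le\eta\ell+O(\e)$ for $0\le t\le\ell$, and
\[
F(a)-F(a+\ell)\le G(1-a)-G(b)+6\e\le\eta\ell+O(\e).
\]
Now use \eqref{eq:local}. Passing from levels to arbitrary radii costs $R^{O(\e)}$, and $R^{O(\e)}\le\de^{-\eta}$ for small $\e$.
\end{proof}

\section{The Bourgain--Li estimate and a consequence}\label{sec:SP}

Our only deep input is the two-dimensional case of \cite[Theorem 1.1]{Li}. The one-dimensional case is due to Bourgain \cite{B10}.

\begin{theorem}[\cite{Li}]\label{thm:Li}
For each $\kappa>0$ there are an integer $k\ge1$ and $c>0$ such that the following holds for all $\omega\in\R^2$ of large enough norm. Let $Z$ be a random point of $[1/2,1]^2$ with
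\[
\PP(|w\cdot Z-t|\le r)\le|\omega|^cr^\kappa
\]
for all unit vectors $w$, all $t\in\R$ and all $r\ge1/|\omega|$. Then $|\EE\,e(\omega\cdot(Z_1\cdots Z_k))|\le|\omega|^{-c}$, where the $Z_i$ are independent copies of $Z$, multiplied coordinatewise.
\end{theorem}

Parity enters the proof of Theorem \ref{thm:even} only through the following lemma.

\begin{lemma}\label{lem:parity}
Let $n$ be odd. There is $\kappa_n>0$ with the following property. If $\rho_1,\rho_2$ are measures on a fixed bounded subset of $\R^n$ and $\rho_i^*(r)\le Kr^{n/2-1/4}$ for $\de\le r\le1$, then
\[
(\rho_1\times\rho_2)\{(p,q):|p\cdot q|\le r\}\lesssim K^2r^{\kappa_n}\qquad(\de\le r\le1).
\]
\end{lemma}
\begin{proof}
We may assume $K=1$. Write $n=2j-1$ and $t=r^{1/(j+1)}$. The $O(t)$-neighborhood of a subspace of dimension at most $j-1$ has $\rho_i$-measure $\lesssim t^{1-j}t^{j-3/4}=t^{1/4}$. By H\"older's inequality, the $j$-th power of the measure to be estimated is
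\[
\lesssim\int\rho_2\{q:|p_i\cdot q|\le r\text{ for }i=1,\dots,j\}\,d\rho_1(p_1)\cdots d\rho_1(p_j).
\]
Outside a set of tuples of measure $\lesssim t^{1/4}$, each $p_i$ is at distance at least $t$ from the span of the preceding ones. For such a tuple, $q$ is confined to within $O(rt^{-j})=O(t)$ of $\{p_1,\dots,p_j\}^\perp$, which has dimension $n-j=j-1$. So the integral is $\lesssim t^{1/4}$.
\end{proof}

Given a unit vector $v_0\in\R^n$, let $\cT$ be the algebra of matrices $M$, each endowed with two numbers $t_1(M),t_2(M)$, such that
\[
Mv_0=t_1(M)v_0,\qquad(M-t_2(M)\Id)\R^n\subset\R v_0.
\]
For $n>1$ these are block triangular matrices, and the two numbers are determined by $M$. For $n=1$ the number $t_2(M)$ is an extra datum. In both cases $t_1,t_2$ are algebra homomorphisms and $\det M=t_1(M)t_2(M)^{n-1}$.

\begin{prop}\label{prop:flat}
Let $n$ be odd and $\kappa>0$. There is $\eta=\eta(n,\kappa)>0$ such that the following holds for small $\de$. Let $M$ be a random element of $\cT$ with $\|M\|,\|M^{-1}\|\le2$ and $(t_1(M),t_2(M))=(\lambda^2,\lambda)$, where $|\lambda-1|\le1/40$. Let $\beta,\beta'$ be measures on $[0,1]^n$. Suppose that for all $r\in[\de,1]$ and $t\in\R$,
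\[
\PP(|\lambda-t|\le r)\le\de^{-\eta}r^\kappa,\qquad\beta^*(r),(\beta')^*(r)\le\de^{-\eta}r^{n/2}.
\]
Then $\EE\langle D_\beta\circ M,D_{\beta'}\rangle\le\de^{-n/2+\eta}$.
\end{prop}
\begin{proof}
Assume that the conclusion fails, and write $D=D_\beta$. The constants in $O(\eta)$ will depend only on $n$ and $\kappa$. Let $k,c$ be given by Theorem \ref{thm:Li} for the exponent $\kappa/3$.

\emph{Step 1: products.} Consider the operator $Th=\EE(h\circ M)$ on $L^2(\R^n)$. Both $\|D\|_2^2$ and $\|D_{\beta'}\|_2^2$ are at most $\de^{-n/2-O(\eta)}$, so $\|TD\|_2^2\ge\de^{-n/2+O(\eta)}$. By Jensen's inequality for the spectral measure of $T^*T$,
\[
\langle(T^*T)^{3k}D,D\rangle\ge\|TD\|_2^{6k}\|D\|_2^{2-6k}\ge\de^{-n/2+O(\eta)}.
\]
We have $T^*Th=\EE\big(|\det M'|^{-1}h\circ(MM'^{-1})\big)$, with $M'$ an independent copy of $M$. Let $N$ be a product of $k$ independent copies of $MM'^{-1}$. From now on, subscripts on random matrices denote independent copies. Since $D\ge0$ and the determinants are $\approx1$, Fourier inversion gives
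\[
\iint\EE\,e(\zeta\cdot N_1N_2N_3v)\,\wh D(\zeta)D(v)\,d\zeta\,dv=\EE\langle D\circ(N_1N_2N_3),D\rangle\ge\de^{-n/2+O(\eta)}.
\]
The region $|\zeta|>\de^{-1-\eta}$ is negligible by the decay of $\wh\chi$. Let $\rho_1$ be the measure $\de^{n/2}\wh D(\zeta)\,d\zeta$ restricted to $|\zeta|\le\de^{-1-\eta}$, and let $\rho_2=D(v)\,dv$. By \eqref{eq:L2} and the assumption on $\beta$,
\begin{equation}\label{eq:rho}
\rho_1^*(r/\de),\ \rho_2^*(r)\le\de^{-O(\eta)}r^{n/2}\qquad(\de\le r\le1).
\end{equation}
In particular both measures have mass at most $\de^{-O(\eta)}$. Hence there is a set $\Gamma\subset\supp\rho_1\times\supp\rho_2$ with $(\rho_1\times\rho_2)(\Gamma)\ge\de^{O(\eta)}$ such that
\begin{equation}\label{eq:large}
|\EE\,e(\zeta\cdot N_1N_2N_3v)|\ge\de^{O(\eta)}\qquad\text{for }(\zeta,v)\in\Gamma.
\end{equation}

\emph{Step 2: differences.} Let $Z$ be a random element of $\cT$. Let $\wt Z=Z-Z'$, where $Z,Z'$ are conditionally independent copies given the value of some function of $Z$, possibly a constant function. One application of Cauchy--Schwarz in each factor shows that
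\begin{equation}\label{eq:CS}
|\EE\,e(\zeta\cdot Z_1Z_2Z_3v)|^8\le\EE\,e(\zeta\cdot\wt Z_1\wt Z_2\wt Z_3v).
\end{equation}

The values of $(t_1,t_2)$ on $MM'^{-1}$ are $(\Lambda^2,\Lambda)$ with $\Lambda=\lambda/\lambda'$, and $\frac34(\Lambda^2,\Lambda)\in[1/2,1]^2$. A strip of width $r$ meets a bounded arc of the parabola in at most two arcs of length $\lesssim r^{1/2}$. So for $\de^3\lesssim r\le1$ it contains $(\Lambda^2,\Lambda)$ with probability $\lesssim\de^{-\eta}r^{\kappa/3}$. Theorem \ref{thm:Li} therefore applies when $\de^{-O(\eta)}\le|\omega|\le\de^{-3}$. Using the trivial bound for smaller $\omega$, we get
\[
\big|\EE\,e\big(\omega\cdot(t_1(N),t_2(N))\big)\big|\le\de^{-O(\eta)}(1+|\omega|)^{-c}\qquad(|\omega|\le\de^{-3}).
\]
Choose $j$ with $2^jc\ge3$, and let $S$ be obtained from $N$ by taking differences $j$ times, without conditioning. This raises the modulus of the above characteristic function to the power $2^j$. By \eqref{eq:L1}, the point $(t_1(S),t_2(S))$ lies in any given square of side $\de^3$ with probability at most $\de^{6-O(\eta)}$.

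Partition $\R$ into intervals $U$ of length $\de^3$. Let $E$ be the difference of two copies of $S$ that are conditionally independent given the interval containing $t_2(S)$. Then $|t_2(E)|\le\de^3$. For $r\ge\de^3$ and $t\in\R$,
\begin{equation}\label{eq:density}
\PP(|t_1(E)-t|\le r)\le\sum_U\sup_{t'}\PP\big(t_2(S)\in U,\ |t_1(S)-t'|\le r\big)\le\de^{-O(\eta)}r,
\end{equation}
because only $O(\de^{-3})$ intervals contribute. Define $E'$, independent of $E$, in the same way with $t_1$ and $t_2$ exchanged. Then $|t_1(E')|\le\de^3$, and $t_2(E')$ obeys the bound \eqref{eq:density}. All these matrices are bounded. By \eqref{eq:CS}, the inequality \eqref{eq:large} remains true with $E$ or $E'$ in place of $N$.

\emph{Step 3: orthogonality.} Up to errors $O(\de^3)$, the matrix $E$ maps into $\R v_0$ and the matrix $E'$ annihilates $v_0$. Therefore
\[
E_1E_2E_3=t_1(E_1)t_1(E_2)E_3+O(\de^3),\qquad E'_1E'_2E'_3=t_2(E'_2)t_2(E'_3)E'_1+O(\de^3).
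\]
By \eqref{eq:density} and Lemma \ref{lem:UP} in one dimension, with phase $pq$ and after rescaling,
\[
|\EE\,e(t\,t_1(E_1)t_1(E_2))|\le\de^{-O(\eta)}(1+|t|)^{-1/2}\qquad(|t|\le\de^{-2}).
\]
The same holds for $t_2(E'_2)t_2(E'_3)$. For $(\zeta,v)\in\Gamma$ we deduce that
\[
\EE(1+|\zeta\cdot Ev|)^{-1/2}\ge\de^{O(\eta)},\qquad\EE(1+|\zeta\cdot E'v|)^{-1/2}\ge\de^{O(\eta)}.
\]
By independence, $|\zeta\cdot(E+E')v|\le\de^{-O(\eta)}$ with probability at least $\de^{O(\eta)}$. By \eqref{eq:density}, we lose at most half of this probability if we also require $|t_1(E)|,|t_2(E')|\ge\de^{O(\eta)}$, with a larger constant. In that case $|\det(E+E')|\ge\de^{O(\eta)}$.

Fubini's theorem now gives one bounded matrix $B$ with $\|B^{-1}\|\le\de^{-O(\eta)}$ and
\[
(\rho_1\times\rho_2)\{(\zeta,v):|\zeta\cdot Bv|\le\de^{-O(\eta)}\}\ge\de^{O(\eta)}.
\]
On the other hand, by \eqref{eq:rho} we can apply Lemma \ref{lem:parity} to the distributions of $p=\de^{1+\eta}\zeta$ and $q=Bv$, with $K=\de^{-O(\eta)}$. It bounds the same measure by $\de^{\kappa_n-O(\eta)}$. This is a contradiction if $\eta$ is small.
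\end{proof}

\section{Typical measures on subspaces}\label{sec:baire}

This section is independent of the previous three. Fix $s\in(0,d)$. For a linear subspace $V\subset\R^d$ with $\dim V\ge s$, let $\cM(V)$ consist of the finite measures on the closed unit ball of $V$ such that
\[
\|\mu\|_t^2=\int_{\R^d}|\wh\mu(\xi)|^2(1+|\xi|)^{t-d}\,d\xi<\infty\qquad\text{for all }t\in(0,s).
\]
The quantity $\|\mu\|_t^2$ is comparable to the $t$-energy of $\mu$. So sets of positive $\mu$-measure have dimension at least $s$, and restrictions of $\mu$ stay in $\cM(V)$. We give $\cM(V)$ the metric $\sum_j2^{-j}\min(1,\|\mu-\mu'\|_{t_j})$, where $t_j\uparrow s$. It is complete, by weak compactness and Fatou's lemma. Splitting into low and high frequencies shows that $\mu_j\to\mu$ if and only if $\mu_j\to\mu$ weakly and $\sup_j\|\mu_j\|_t<\infty$ for each $t<s$. The last condition holds if $\mu_j^*(r)\lesssim r^s$ uniformly in $j$.

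Let $Z\subset V$ be closed and Lebesgue null in $V$. By a \emph{test measure} we mean a measure on $V$ with a continuous density whose support lies in the open unit ball and avoids $Z$. Test measures are dense in $\cM(V)$: contract slightly, mollify within $V$, and cut off near $Z$.

\begin{lemma}\label{lem:slice}
Let $\Phi$ be a smooth submersion of $V\setminus Z$ into an open set $O\subset\R^k$. Let $\lambda_j$ be measures on $O$ that converge vaguely to Lebesgue measure. Suppose that on each compact subset of $O$ they satisfy $\lambda_j^*(r)\lesssim r^\kappa$ uniformly in $j$, where $\dim V-k+\kappa\ge s$. Then each test measure $\mu$ is the limit in $\cM(V)$ of measures $\mu_j$ supported on $\supp\mu\cap\Phi^{-1}(\supp\lambda_j)$.
\end{lemma}
\begin{proof}
By a partition of unity we may work in smooth coordinates in which $\Phi$ is the projection to the first $k$ coordinates. If $\mu$ has density $h$ in these coordinates, take $\mu_j=h\cdot(\lambda_j\times\mathrm{Leb})$.
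\end{proof}

A basic example, for $\gamma\in(0,1]$ and $\eta\in(0,1/4)$, is obtained by spreading mass $1/j$ uniformly over each of the intervals
\begin{equation}\label{eq:comb}
[i/j-r_j,\ i/j+r_j],\qquad i\in\Z,\quad r_j=\eta j^{-1/\gamma}.
\end{equation}
These measures satisfy the hypotheses with $\kappa=\gamma$, and $jr_j^\gamma=\eta^\gamma$.

Let $\mathcal S(U,U')$ be one of the two set functions
\[
\cH^\gamma_\infty(U\cdot U')\quad\text{(the unpinned case)},\qquad\sup_{y\in U'}|\Pi_y(U)|\quad\text{(the pinned case)}.
\]
Both are monotone and subadditive in each variable.

\begin{definition}
A pair of measures $(\mu,\mu')$ is \emph{$\e$-thin} if there are open sets $U,U'\subset\R^d$ such that $\mu(U^c)$, $\mu'(U'^c)$ and $\mathcal S(U,U')$ are all less than $\e$. A pair of subspaces $(V,W)$ is \emph{good} if, for each $\e>0$, the $\e$-thin pairs are dense in $\cM(V)\times\cM(W)$.
\end{definition}

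Being $\e$-thin is an open condition, since the measure of a closed set is upper semicontinuous under weak convergence.

\begin{lemma}\label{lem:glue}
Let $k=\lfloor d/2\rfloor+1$ and $s\le k$. Suppose that $(V,W)$ is good whenever $\dim V=\dim W=k$ and $W\supset V^\perp$. Then $(\R^d,\R^d)$ is good.
\end{lemma}
\begin{proof}
We may assume $d>2$. Fix $V$ of dimension $k$, and choose orthonormal coordinates so that $V$ is spanned by the first $k$ basis vectors. On $\{y_1\ne0\}$ put
\[
\Phi(y)=(y_2/y_1,\dots,y_{d-k+1}/y_1).
\]
As $d-k+1\le k$, each fiber of $\Phi$ lies in a $k$-dimensional subspace containing $V^\perp$. Apply Lemma \ref{lem:slice} with $\kappa=0$ and normalized counting measures on $j^{-1}\Z^{d-k}$. It shows that the finite sums
\begin{equation}\label{eq:sums}
\mu_1+\dots+\mu_N,\qquad\mu_i\in\cM(W_i),\quad\dim W_i=k,\quad W_i\supset V^\perp,
\end{equation}
are dense in $\cM(\R^d)$.

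Fix such $W_1,\dots,W_N$. In $\cM(V)\times\prod_i\cM(W_i)$, each of the conditions that $(\mu,\mu_i)$ be $(\e/N)$-thin is open and dense. So they all hold on a dense set. If $U_i,U_i'$ are the corresponding open sets, then $\bigcap U_i$ and $\bigcup U_i'$ show that $(\mu,\sum\mu_i)$ is $\e$-thin. Hence $(V,\R^d)$ is good for every $k$-dimensional $V$.

By \eqref{eq:sums}, finite sums of measures on $k$-dimensional subspaces are dense in $\cM(\R^d)$. Repeating the last paragraph in the first variable, we conclude that $(\R^d,\R^d)$ is good.
\end{proof}

\begin{prop}\label{prop:typical}
Suppose $(\R^d,\R^d)$ is good, and in the unpinned case suppose also that $s\le d-1+\gamma$. Then there is a compact set $A$ with $\hdim(A)\ge s$ such that $\cH^\gamma(\Pi(A))=0$ in the unpinned case, and $|\Pi_y(A)|=0$ for all $y\in A$ in the pinned case.
\end{prop}
\begin{proof}
Let $\mathcal O_\e$ be the set of $\mu\in\cM(\R^d)$ for which there are finitely many open sets $U_i$ of diameter less than $\e$ with
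\[
\mu\Big(\R^d\setminus\bigcup U_i\Big)<\e,\qquad\sum_{i\ne i'}\mathcal S(U_i,U_{i'})<\e.
\]
This set is open. To see that it is dense, write $\mu=\sum_{i\le N}\mu_i$, with $\mu_i$ supported in an open ball $B_i$ of diameter less than $\e$. Put $\e'=\e/(2N^2)$. An arbitrarily small perturbation of $(\mu_1,\dots,\mu_N)$ makes all pairs $(\mu_i,\mu_{i'})$ with $i\ne i'$ be $\e'$-thin, while keeping $\mu_i(B_i^c)<\e'$. Take $U_i$ to be the intersection of $B_i$ with the $2(N-1)$ open sets associated to $\mu_i$.

In the unpinned case, let also $\mathcal O'_\e$ be the set of $\mu$ for which some open $U$ has $\mu(U^c)<\e$ and $\cH^\gamma_\infty\{|x|^2:x\in U\}<\e$. It is open. It is dense by Lemma \ref{lem:slice}, applied with $\Phi(x)=|x|^2$, $Z=\{0\}$ and the measures \eqref{eq:comb} for small $\eta$.

By Baire's theorem, some $\mu\ne0$ lies in all of these sets for $\e=2^{-j}$, $j\ge1$. If $j_0$ is large, there is a compact set $A$ of positive $\mu$-measure that is contained in the associated sets $\bigcup U_i$ and $U$ for every $j\ge j_0$. Then $\hdim(A)\ge s$.

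Fix $r>0$. Once $2^{-j}<r$, points of $A$ at distance at least $r$ lie in different sets $U_i$. In the unpinned case it follows that $\{x\cdot y:x,y\in A,|x-y|\ge r\}$ is $\cH^\gamma$-null, and so is $\{|x|^2:x\in A\}$. In the pinned case it follows that $|\Pi_y(A\setminus B(y,r))|=0$ for all $y\in A$. Now let $r\to0$.
\end{proof}

\section{Proofs of main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:even}}

Here $n=d-1$ is odd. Let $\kappa=\kappa_n$ be given by Lemma \ref{lem:parity}, and let $\eta_0=\eta(n,\kappa/4)$ be given by Proposition \ref{prop:flat}. Put $\eta=\min(1,\eta_0,\kappa)/40$. Choose $\e=1/m\le1/4$ small enough for Corollary \ref{cor:window}. We prove the theorem with $\e_d=\e$, using the notation of Section \ref{sec:UP} with $s=(d+1)/2-\e$.

\textbf{Claim.} If $R$ is large, no pair of classes is near-extremal.

Assume the claim. By \eqref{eq:nuK} and the symmetry $\nu_{X,Y}=\nu_{Y,X}$, every pair of classes satisfies $\int_R^{2^mR}|\wh{\nu_{X,Y}}|^2\lesssim R^{-\e}$. The discarded cubes change $\wh\nu$ by at most $2/R$. So
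\[
\int_R^{2^mR}|\wh\nu|^2\lesssim(\log R)^{4m}R^{-\e}+R^{-1}.
\]
Summing over $R$, we find that $\nu$ has an $L^2$ density. As $\nu$ is supported on the logarithm of a compact subset of $\Pi(A)$, the theorem follows.

To prove the claim, suppose that $(X,Y)$ is near-extremal, and take $a,b,\de$ from Corollary \ref{cor:window}. Note that $\de\to0$ as $R\to\infty$. Let $\theta$ be the random point equal to $\theta_I$ with probability $\sigma(I)$, where $I$ runs over all cubes of level $a$. Likewise, choose cubes $J,J'$ of level $b$ independently according to $\sigma$, and write $\vp=\vp_J$, $\vp'=\vp_{J'}$. By \eqref{eq:C},
\begin{equation}\label{eq:M}
M:=C(\theta,\vp)^{-1}C(\theta,\vp')=\lambda(\theta)\Big(\Id+\frac{(\vp-\vp')\theta^T}{1+\theta\cdot\vp'}\Big),\qquad\lambda(\theta)=\frac{1+\theta\cdot\vp}{1+\theta\cdot\vp'}.
\end{equation}

Put $H(J,J')=\EE_\theta\langle D_{\beta_J}\circ M,D_{\beta_{J'}}\rangle$. By \eqref{eq:second} and Corollary \ref{cor:window}, the mean of $H$ is $\gtrsim\de^{-n/2+4\eta}$, while $H\lesssim\de^{-n/2-2\eta}$ everywhere. So with probability at least $\de^{7\eta}$,
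\begin{equation}\label{eq:H}
H(J,J')\ge\de^{-n/2+5\eta}.
\end{equation}

Next we check that $\lambda$ is not concentrated. If $\theta'$ is an independent copy of $\theta$, a direct calculation gives
\[
\lambda(\theta)-\lambda(\theta')=\frac{1+\theta'\cdot\vp'}{1+\theta\cdot\vp'}\,(\theta-\theta')\cdot C(\theta',\vp')(\vp-\vp').
\]
Condition on $\theta',\vp'$, and apply Lemma \ref{lem:parity} to $p=\theta-\theta'$ and $q=C(\theta',\vp')(\vp-\vp')$. Its hypothesis holds with $K\lesssim1$, by \eqref{eq:sigma} and because $R^{-a},R^{-b}\le\de$. Thus $|\lambda(\theta)-\lambda(\theta')|\le r$ has probability $\lesssim r^\kappa$ for $r\ge\de$, and so
\[
\EE_{J,J'}\,\EE_{\theta,\theta'}\big(|\lambda(\theta)-\lambda(\theta')|+\de\big)^{-\kappa/2}\lesssim1.
\]
By Markov's inequality we can fix $J,J'$ satisfying \eqref{eq:H} for which the inner expectation is at most $\de^{-8\eta}$. For this pair $\PP(|\lambda(\theta)-t|\le r)^2\lesssim\de^{-8\eta}r^{\kappa/2}$, and hence
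\[
\PP(|\lambda(\theta)-t|\le r)\le\de^{-5\eta}r^{\kappa/4}\qquad(t\in\R,\ \de\le r\le1).
\]
In particular $\lambda$ is not constant, so $\vp\ne\vp'$.

Let $v_0=(\vp-\vp')/|\vp-\vp'|$. By \eqref{eq:M} we have $M\in\cT$, with $t_1(M)=\lambda^2$ and $t_2(M)=\lambda$. The choice of $\Omega$ ensures that $|\lambda-1|\le1/40$ and $\|M\|,\|M^{-1}\|\le2$. Proposition \ref{prop:flat} then gives $H(J,J')\le\de^{-n/2+\eta_0}$. This contradicts \eqref{eq:H} and proves the claim. \qed

\subsection{Proof of Theorem \ref{thm:odd}}

We use the unpinned case of Section \ref{sec:baire}, with $s=(d-1)/2+\gamma$. Let $V,W$ have dimension $(d+1)/2$, with $W\supset V^\perp$. Then $W=V^\perp\oplus\R v$ for a unit vector $v\in V$, and
\[
x\cdot y=(x\cdot v)(y\cdot v)\qquad(x\in V,\ y\in W).
\]
On each of $V$ and $W$ let $Z=\{x\cdot v=0\}$ and $\Phi(x)=\log|x\cdot v|$. Given test measures $\mu,\mu'$, apply Lemma \ref{lem:slice} with the measures \eqref{eq:comb} to get $\mu_j\to\mu$ and $\mu'_j\to\mu'$.

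For $x\in\supp\mu_j$ and $y\in\supp\mu'_j$, the number $\log|x\cdot y|$ lies in a fixed bounded interval and within $2r_j$ of $j^{-1}\Z$. So if $U,U'$ are small enough neighborhoods of the supports, then $U\cdot U'$ is covered by $O(j)$ intervals of length $O(r_j)$. Its $\gamma$-dimensional content is $O(\eta^\gamma)$, with a constant that does not depend on $\eta$ or $j$. As $\eta$ is arbitrary, $(V,W)$ is good.

Lemma \ref{lem:glue} and Proposition \ref{prop:typical} provide a compact $A$ with $\hdim(A)\ge s$ and $\cH^\gamma(\Pi(A))=0$. Its dimension cannot exceed $s$, by \eqref{eq:known} and \eqref{eq:dim}. \qed

\subsection{Proof of Theorem \ref{thm:examples}}

Let $V,W$ have dimension $d/2+1$, with $W\supset V^\perp$. Then $V\cap W$ is a plane, which we identify with $\R^2$. If $\Phi$ is the orthogonal projection onto it, then $x\cdot y=\Phi(x)\cdot\Phi(y)$ for $x\in V$ and $y\in W$. By Lemma \ref{lem:glue} and Proposition \ref{prop:typical}, it suffices to show that $(V,W)$ is good. We take $s=d/2-1+\kappa$, where $\kappa=5/4$ in the unpinned case (with $\gamma=1$) and $\kappa=3/2$ in the pinned case.

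We apply Lemma \ref{lem:slice} on $V$ and on $W$, with $O=\R^2\setminus\{0\}$. So it is enough to construct, for each small $\eta>0$, two sequences of measures on $O$ satisfying the hypotheses of that lemma, such that $\mathcal S=O(\eta)$ on small neighborhoods of their supports within any fixed compact subset of $O$. All estimates below are made in such a compact set. The Frostman constants may depend on $\eta$.

Let $P_Q$ be the set of primitive vectors $p\in\Z^2$ with $Q\le|p|\le2Q$. It has $\approx Q^2$ elements. Their directions are $\gtrsim Q^{-2}$ apart and equidistribute as $Q\to\infty$.

\emph{Part (i).} We use the same measure $\lambda_Q$ for both sequences. Consider the points
\[
z=e^{i/Q^8}\Big(\frac pQ+\frac w{Q^{13}}\Big),\qquad i\in\Z,\quad p\in P_Q,\quad w\in\Z^2,\ |w|\le\eta Q^5.
\]
Spread mass $c_Q|z|^2$ uniformly over each disc $B(z,Q^{-16})$. The points equidistribute in logarithmic polar coordinates. So for a suitable $c_Q\approx Q^{-20}$, the resulting measures $\lambda_Q$ converge vaguely to Lebesgue measure on $O$.

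The points with given $(i,p)$ form a cluster of diameter $\lesssim Q^{-8}$ and mass $\approx Q^{-10}$. The clusters lie along $\approx Q^2$ rays, at spacing $\approx Q^{-8}$. Therefore
\[
\lambda_Q^*(r)\lesssim
\begin{cases}
r^2+rQ^{-2},&Q^{-8}\le r\le1,\\
r^2Q^6,&Q^{-13}\le r\le Q^{-8},\\
Q^{-20},&Q^{-16}\le r\le Q^{-13},\\
r^2Q^{12},&r\le Q^{-16}.
\end{cases}
\]
In each case this is $\lesssim r^{5/4}$. The dot product of two points near the support has the form
\[
e^{(i+i')/Q^8}\Big(\frac{p\cdot p'}{Q^2}+\frac{p\cdot w'+p'\cdot w}{Q^{14}}\Big)+O(Q^{-16}).
\]
The integers $i+i'$, $p\cdot p'$ and $p\cdot w'+p'\cdot w$ take $O(Q^8)$, $O(Q^2)$ and $O(\eta Q^6)$ values respectively. So the dot products lie in a set of measure $O(\eta)$, as required.

\emph{Part (ii).} Here we use the lattice example for exceptional projections, which goes back to Kaufman and Mattila \cite{KM}. Let $\lambda_Q$ be normalized area on the discs of radius $\eta Q^{-4}$ centered at the points of $Q^{-3}\Z^2$. Let $\lambda'_Q$ be normalized area on the sectors of aperture $\eta Q^{-4}$ around the directions of $P_Q$. Both converge vaguely to Lebesgue measure.

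For $Q^{-4}\le r\le1$ we have $\lambda_Q^*(r)\lesssim r^2+Q^{-6}$ and $(\lambda'_Q)^*(r)\lesssim r^2+rQ^{-2}$. For smaller $r$ both are $\lesssim r^2Q^2$. All these bounds are $\lesssim r^{3/2}$.

If $y$ is near the sector of $p$ and $x$ is near $\supp\lambda_Q$, then $x\cdot y$ lies within $O(\eta Q^{-4})$ of $|y||p|^{-1}Q^{-3}\Z$. For fixed $y$, this confines $x\cdot y$ to $O(Q^4)$ intervals of total length $O(\eta)$. So $(V,W)$ is good in the pinned case. The resulting set has dimension exactly $(d+1)/2$, by the pinned bound recalled after \eqref{eq:known}. \qed

\end{document}
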